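\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Skoda integrability under a Ricci lower bound,\\ with applications to Calabi-Yau families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\maketitle

\begin{abstract}
We prove a Skoda type estimate on compact K\"ahler manifolds whose constants depend only on the dimension, a Ricci lower bound and the diameter. On every Calabi-Yau manifold this determines the best exponent up to a dimensional factor. For algebraic Calabi-Yau families over a base of any dimension, we obtain a uniform estimate for all exponents below the alpha invariant.
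\end{abstract}

\section{Introduction}

Let $(Y,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $PSH_0(Y,\omega)$ be the set of $\omega$-psh functions with supremum zero. A \emph{Skoda type inequality} for a probability measure $d\mu$ is a bound
\begin{equation}\label{Skoda}
\int_Y e^{-\alpha u}d\mu\leq A,\qquad \forall u\in PSH_0(Y,\omega).
\end{equation}
Tian \cite{Tian} proved such a bound for smooth measures on a fixed manifold, and the supremum of the admissible exponents is his invariant $\alpha(Y,\omega)$. If $Y$ is Calabi-Yau, meaning that $K_Y$ has a trivialising section $\Omega$, the natural choice is the \emph{Calabi-Yau measure}, the probability measure proportional to $\Omega\wedge\overline\Omega$. Our starting point is a theorem of Yang Li.

\begin{thm}\label{Li}\cite[Thm 1.3]{Li}
Let $X\to S\setminus\{0\}$ be a polarised algebraic family of Calabi-Yau manifolds over a punctured curve with local coordinate $t$. Let $\omega_X$ be a Fubini-Study metric, $\omega_t=|\log|t||^{-1}\omega_X|_{X_t}$, and $d\mu_t$ the Calabi-Yau measure. Then (\ref{Skoda}) holds for $(X_t,\omega_t,d\mu_t)$ with some $\alpha,A>0$ independent of small $t$.
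\end{thm}

\begin{rmk}
This has been extended to measures with analytic singularities by Boucksom \cite{Boucksom}, to induced volume forms in K\"ahler degenerations by Cao \cite{Cao}, and along the K\"ahler-Ricci flow by Han \cite{Han}. Di Nezza-Guedj-Guenancia \cite{DGG} treat families of K\"ahler-Einstein varieties. In these works the constants depend on the family. Lower bounds for the alpha invariant that do not refer to a family are known for K-semistable Fano manifolds \cite{FO}, and follow from the partial $C^0$-estimate \cite{DS}\cite{LS} for polarised non-collapsed manifolds.
\end{rmk}

Our main result dispenses with the family, the polarisation and the Calabi-Yau condition. It also allows arbitrary volume collapse.

\begin{thm}\label{main}(Universal Skoda estimate)
For $n\geq1$ and $\kappa\geq0$ there is $c=c(n,\kappa)>0$ with the following property. If $\diam(Y,\omega)\leq D$ and $\Ric(\omega)\geq-\kappa D^{-2}\omega$, then for $d\mu=\omega^n/\int_Y\omega^n$,
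\[
\int_Y e^{-cu/D^2}d\mu\leq2,\qquad\forall u\in PSH_0(Y,\omega).
\]
In particular $\alpha(Y,\omega)\geq cD^{-2}$.
\end{thm}

The proof uses convexity of the twisted K-energy in place of coordinate charts. It is inspired by Borell's lemma \cite{Borell} and by E.~Milman's principle \cite{Milman} that convexity upgrades weak concentration to exponential concentration.

For the Calabi-Yau measure we may take any background metric, and the estimate is then optimal on each individual manifold.

\begin{thm}\label{CY}(Optimal Skoda scale)
Let $Y$ be Calabi-Yau with Calabi-Yau measure $d\mu$, and let $\omega$ be any K\"ahler metric on $Y$. Let $\omega_{CY}=\omega+\sqrt{-1}\partial\bar\partial\phi$ be the Ricci-flat metric, with $\sup\phi=0$, and put
\[
D=\diam(Y,\omega_{CY}),\qquad\Lambda=\sup_{u\in PSH_0(Y,\omega)}\int_Y|u|\,d\mu.
\]
There are constants $c_n,C_n>0$ depending only on $n$, such that
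\[
\int_Ye^{-c_nu/\Lambda}d\mu\leq2,\qquad\forall u\in PSH_0(Y,\omega),
\]
and $C_n^{-1}\Lambda\leq\norm{\phi}_{L^\infty}+D^2\leq C_n\Lambda$.
\end{thm}

By Jensen's inequality, (\ref{Skoda}) with $A=2$ forces $\alpha\leq\Lambda^{-1}\log2$, so only the value of $c_n$ could be improved.

In algebraic families one can also allow much larger exponents. Let $B$ be a smooth quasi-projective variety, and let $X\subset B\times\mathbb{CP}^N$ be a closed subvariety, smooth over $B$, whose fibres $X_b$ are connected Calabi-Yau $n$-folds of degree $d$. Let $\omega_b$ be the restriction of $\sqrt{-1}\partial\bar\partial\log\sum|Z_i|^2$ to $X_b$, and $d\mu_b$ the Calabi-Yau measure. Fix a proper continuous semialgebraic function $\rho:B\to[2,\infty)$. One choice is $2$ plus the inverse chordal distance to the boundary in a projective closure of $B$. For a closed semialgebraic set $T\subset B$, such as $T=B$, put
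\[
\alpha_T=\inf_{b\in T}\alpha(X_b,\omega_b).
\]
Lelong numbers on $X_b$ are bounded by the degree, so Skoda's integrability theorem gives $\alpha_T\geq1/d$.

\begin{thm}\label{family}(Full range of exponents)
For every $0<\alpha<\alpha_T$ there is $C$ such that
\[
\int_{X_b}e^{-\gamma u}d\mu_b\leq\rho(b)^{C\gamma},\qquad\forall b\in T,\quad 0\leq\gamma\leq\alpha,\quad u\in PSH_0(X_b,\omega_b).
\]
\end{thm}

\begin{cor}\label{curve}
In the setting of Theorem \ref{Li}, let $\alpha_*=\liminf_{t\to0}\alpha(X_t,\omega_X|_{X_t})$, which is positive. For every $0<\alpha<\alpha_*$ there is $C$ such that for small $t$,
\[
\sup_{u\in PSH_0(X_t,\omega_t)}\int_{X_t}e^{-\beta u}d\mu_t\leq e^{C\beta},\qquad\forall\,0\leq\beta\leq\alpha|\log|t||.
\]
This is false for $\alpha>\alpha_*$. If the essential skeleton has positive dimension, then the left side is also at least $e^{\beta/C}$.
\end{cor}

Thus Theorem \ref{Li} holds with \emph{every} fixed exponent. Another consequence is the following.

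\begin{thm}\label{Linfty}(Uniform $L^\infty$-estimates)
\begin{enumerate}
\item In the setting of Theorem \ref{main}, let $\psi$ be a K\"ahler potential with $\sup\psi=0$ and $(\omega+\sqrt{-1}\partial\bar\partial\psi)^n=f\omega^n$. Then for every $q>1$,
\[
\norm{\psi}_{L^\infty}\leq C(n,\kappa)\,\frac{q}{q-1}\,D^2\log\big(2\norm{f}_{L^q(d\mu)}\big).
\]
\item In the setting of Theorem \ref{family}, the Ricci-flat metrics $\omega_{CY,b}=\omega_b+\sqrt{-1}\partial\bar\partial\phi_b$, with $\sup\phi_b=0$, satisfy
\[
\norm{\phi_b}_{L^\infty}+\diam(X_b,\omega_{CY,b})^2\leq C\log\rho(b),\qquad\forall b\in B.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Over a curve, the bounds in part 2 are due to Li \cite{Li} and Li-Tosatti \cite{LT}, and the limit of the rescaled potentials is identified in \cite{LiHybrid}. Over a curve, Theorem \ref{family} for some small $\alpha$ can also be assembled from \cite{Li}, \cite{DGG} and the density bounds in \cite{Han}. Its new features are the sharp threshold and the arbitrary base. The passage from Skoda type bounds to diameter bounds, opposite in direction to Theorem \ref{main}, is developed in \cite{GPSS}\cite{GT}. We do not determine the best constant $c(n,\kappa)$, nor treat the endpoint $\alpha=\alpha_T$.
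\end{rmk}

\section{Universal Skoda inequality}

This section proves Theorem \ref{main}. Replacing $(\omega,u)$ by $(D^{-2}\omega,D^{-2}u)$, we assume throughout that
\[
\diam(Y,\omega)\leq1,\qquad\Ric(\omega)\geq-\kappa\omega.
\]
We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $\Delta=\operatorname{tr}_\omega dd^c$, $V=\int_Y\omega^n$ and $d\mu=\omega^n/V$. All $L^q$-norms are taken with respect to $d\mu$. The constants $C_1,C_2,\delta$ depend only on $n$ and $\kappa$. For standard pluripotential theory we refer to \cite{GZ}. In particular, every $\omega$-psh function is a decreasing limit of smooth ones.

\subsection{Heat kernel and $L^1$ estimates}

Let $K_s(x,y)$ be the kernel of $e^{s\Delta}$ with respect to the probability measure $d\mu$. The Li-Yau upper bound and Harnack inequality \cite{LY}, together with the Bishop-Gromov bound $\mu(B(x,r))\geq c(n,\kappa)r^{2n}$ for $r\leq1$, give $C_1\geq1$ such that
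\begin{equation}\label{heat}
K_s(x,y)\leq C_1s^{-n}\quad(0<s\leq1),\qquad K_1(x,y)\geq C_1^{-1}.
\end{equation}
Because $d\mu$ is normalised, no lower bound on $V$ is needed.

\begin{lem}\label{L1}(Global $L^1$-estimate)
If $u\in PSH_0(Y,\omega)$, then $\norm{u}_{L^1}\leq nC_1$.
\end{lem}

\begin{proof}
From $\Delta u\geq-n$ we get $u\leq e^{\Delta}u+n$, first for smooth $u$ and then by approximation. At a maximum point of $u$ this gives $0\leq n-C_1^{-1}\norm{u}_{L^1}$.
\end{proof}

\begin{lem}\label{small}(Small support)
Let $w\leq0$ be $\omega$-psh with bounded Laplacian, and suppose $0<p:=\mu(\{w<0\})\leq(2C_1)^{-1}$. Then $\norm{w}_{L^1}\leq C_2\,p^{1+1/n}$.
\end{lem}

\begin{proof}
As $w\in W^{2,2}$, we have $\Delta w=0$ almost everywhere on $\{w=0\}$. Since $\Delta w\geq-n$ and $\int\Delta w\,d\mu=0$, it follows that $\norm{\Delta w}_{L^1}\leq2np$. Hence $\norm{w-e^{s\Delta}w}_{L^1}\leq2nps$. Integrating over $\{w<0\}$ and using (\ref{heat}), for $s\leq 1$ we get
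\[
\norm{w}_{L^1}\leq2nps+p\norm{e^{s\Delta}w}_{L^\infty}\leq2nps+C_1ps^{-n}\norm{w}_{L^1}.
\]
Take $s=(2C_1p)^{1/n}$ and absorb the last term.
\end{proof}

\subsection{Convexity}

For bounded $\omega$-psh $w$, put $\MA(w)=\omega_w^n/V$ and
\[
E(w)=\frac1{(n+1)V}\sum_{j=0}^n\int_Yw\,\omega_w^j\wedge\omega^{n-j},\qquad G(w)=E(w)-\int_Yw\MA(w).
\]
The entropy is $H(w)=\int F\log F\,d\mu$ if $\MA(w)=F\,d\mu$, and $H(w)=+\infty$ if there is no such density. The energy $E$ satisfies the concavity inequality
\begin{equation}\label{concave}
E(w)-E(v)\leq\int_Y(w-v)\MA(v).
\end{equation}
If $w\leq0$, then every term in $E(w)$ is nonpositive. Together with (\ref{concave}) for the pair $(0,w)$, this gives
\begin{equation}\label{energy}
|E(w)|\leq\int_Y|w|\MA(w)\leq(n+1)|E(w)|,\qquad0\leq G(w)\leq n|E(w)|.
\end{equation}

The \emph{weak geodesic} $(w_\tau)_{0\leq\tau\leq1}$ from $0$ to $w$ is the largest $\omega$-psh function on $Y\times\{0<\operatorname{Re}z<1\}$ that depends on $z$ only through $\tau=\operatorname{Re}z$ and has boundary values at most $0$ and $w$. If $-M\leq w\leq0$, then $w$ and $-\tau M$ are competitors, so
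\begin{equation}\label{barrier}
\max(w,-\tau M)\leq w_\tau\leq0.
\end{equation}
The energy is affine along the geodesic: $E(w_\tau)=\tau E(w)$. We use the following theorem of Berman-Berndtsson \cite{BB}, in the form proved by Berman-Darvas-Lu.

\begin{thm}\label{BDL}\cite[Thm 1.2]{BDL}
For a smooth closed $(1,1)$-form $\chi\geq0$, the twisted K-energy
\[
\mathcal K_\chi(w)=H(w)+\bar S_\chi E(w)-\frac1V\sum_{j=0}^{n-1}\int_Yw\,(\Ric(\omega)-\chi)\wedge\omega_w^j\wedge\omega^{n-1-j},
\]
where $\bar S_\chi=nV^{-1}\int_Y(\Ric(\omega)-\chi)\wedge\omega^{n-1}$, is convex along weak geodesic segments with finite energy endpoints.
\end{thm}

We take $\chi=\Ric(\omega)+\kappa\omega$. Then $\bar S_\chi=-n\kappa$, and the last term in $\mathcal K_\chi$, including its sign, equals $\kappa\big((n+1)E(w)-\int w\MA(w)\big)$. Thus $\mathcal K_\chi=H+\kappa G$.

\begin{prop}\label{key}(Energy-entropy inequality)
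Let $w$ be $\omega$-psh with $-M\leq w\leq0$ and $H(w)<\infty$, where $M>0$. Then for all $0<\tau\leq1$,
\[
\frac{|E(w)|}{M}\leq\tau\big(H(w)+n\kappa|E(w)|\big)+\frac{2\norm{w}_{L^1}}{\tau M}.
\]
\end{prop}

\begin{proof}
Since $\mathcal K_\chi(0)=0$, convexity and (\ref{energy}) give
\[
H(w_\tau)\leq\mathcal K_\chi(w_\tau)\leq\tau\mathcal K_\chi(w)\leq\tau\big(H(w)+n\kappa|E(w)|\big).
\]
In particular $\MA(w_\tau)=F\,d\mu$ for some density $F$. Put $g=-w_\tau/(\tau M)$. By (\ref{barrier}), $0\leq g\leq1$ and $g\leq|w|/(\tau M)$. Young's inequality gives
\[
gF\leq F\log F-F+e^g\leq F\log F-F+1+2g.
\]
Integrating,
\[
\int_Yg\MA(w_\tau)\leq H(w_\tau)+\frac{2\norm{w}_{L^1}}{\tau M}.
\]
By (\ref{energy}) the left side is at least $|E(w_\tau)|/(\tau M)=|E(w)|/M$.
\end{proof}

\subsection{Envelopes as test functions}

Let $\ell\geq1$, and let $\psi$ be a smooth K\"ahler potential with
\[
\MA(\psi)=f\,d\mu,\qquad f\leq e^\ell,\qquad\min_Y\psi=0.
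\]
For $M>0$ let $w^M$ be the largest $\omega$-psh function below $\min(0,\psi-M)$, and put
\[
p(M)=\mu(\{w^M<0\}).
\]
The constant $-M$ is a competitor, so $-M\leq w^M\leq0$. Also $w^M$ decreases as $M$ increases. By Darvas-Rubinstein \cite[Thm 2.5]{DR} and Darvas \cite[Prop. 2.2]{Darvas}, $w^M$ has bounded Laplacian and
\begin{equation}\label{rooftop}
\MA(w^M)=\mathbf 1_{\{w^M=0\}}\,d\mu+\mathbf 1_{\{w^M=\psi-M<0\}}\,f\,d\mu.
\end{equation}
Both $\MA(w^M)$ and $d\mu$ are probability measures, so the second term has mass exactly $p(M)$.

\begin{lem}\label{envelope}
For all $M>0$,
\[
H(w^M)\leq\ell\,p(M),\qquad\frac12\,p(M/2)\leq\frac{|E(w^M)|}{M}\leq p(M).
\]
Moreover $p(M)\geq c'M^n$ for small $M$, where $c'>0$ may depend on $Y,\omega,\psi$.
\end{lem}

\begin{proof}
The two upper bounds follow from (\ref{rooftop}) and (\ref{energy}). For the lower bound on the energy, let $v=w^{M/2}$. Then $w^M\leq v$ everywhere. On the set $\{v=\psi-M/2<0\}$, which has $\MA(v)$-mass $p(M/2)$, we have $w^M\leq\psi-M=v-M/2$. Since $E(v)\leq0$, (\ref{concave}) gives
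\[
E(w^M)\leq\int_Y(w^M-v)\MA(v)\leq-\frac M2\,p(M/2).
\]
Finally, $\{w^M<0\}$ contains $\{\psi<M\}$. As $\psi$ is smooth, this set contains a ball of radius a fixed multiple of $\sqrt M$ around a minimum point of $\psi$.
\end{proof}

\subsection{Lower bound on the mass}

The heart of the proof is that $p(\ell)$ cannot be small. We use a halving argument, in the spirit of Ko\l odziej's iteration \cite{Kolodziej}. The non-uniform constant $c'$ serves only to reach a contradiction, and does not enter the result.

\begin{prop}\label{mass}(Mass estimate)
There is $\delta=\delta(n,\kappa)>0$ such that $p(\ell)\geq\delta^n$.
\end{prop}

\begin{proof}
Choose $0<\delta\leq1$ with
\[
\delta^n\leq(2C_1)^{-1},\qquad2\sqrt\delta\,(1+n\kappa+2C_2)\leq2^{-n-1}.
\]
Call $M>0$ \emph{bad} if $p(M)^{1/n}\leq\delta\min(1,M/\ell)$. It suffices to show that no $M$ is bad.

Suppose $M$ is bad. Write $p=p(M)$, which is positive, and set
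\[
\tau=\frac{p^{1/n}}{\sqrt\delta\,M}.
\]
Then
\[
\tau\ell\leq\sqrt\delta,\qquad\tau M\leq\sqrt\delta,\qquad\frac{p^{1/n}}{\tau M}=\sqrt\delta.
\]
In particular $\tau\leq1$, because $\ell\geq1$. Apply Proposition \ref{key} to $w^M$, and estimate each term by Lemmas \ref{small} and \ref{envelope}:
\[
\frac12\,p(M/2)\leq\tau\ell\,p+n\kappa\,\tau M\,p+\frac{2C_2\,p^{1+1/n}}{\tau M}\leq\sqrt\delta\,(1+n\kappa+2C_2)\,p.
\]
Thus $p(M/2)\leq2^{-n-1}p(M)$. This implies $p(M/2)^{1/n}\leq\frac12p(M)^{1/n}$, so $M/2$ is bad too. By induction $p(2^{-j}M)\leq2^{-j(n+1)}$ for all $j$. For large $j$ this contradicts $p(2^{-j}M)\geq c'2^{-jn}M^n$.
\end{proof}

\subsection{Global Skoda estimate}

We need the standard Chern-Levine-Nirenberg inequality, with its constant.

\begin{lem}\label{CLN}
If $u\in PSH_0(Y,\omega)$ and $w$ is $\omega$-psh with $-M\leq w\leq0$, then
\[
\int_Y|u|\MA(w)\leq\norm{u}_{L^1}+nM.
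\]
\end{lem}

\begin{proof}
By truncation and monotone convergence we may assume that $u$ is bounded. For $\Theta_j=\omega_w^j\wedge\omega^{n-1-j}$, integration by parts gives
\[
\int_Y(-u)(\omega_w-\omega)\wedge\Theta_j=\int_Y(-w)(\omega_u-\omega)\wedge\Theta_j\leq M\int_Y\omega_u\wedge\Theta_j=MV.
\]
Sum over $0\leq j\leq n-1$ and divide by $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\in PSH_0(Y,\omega)$ and $\lambda>0$, and suppose the open set $U=\{u<-\lambda\}$ is nonempty. Put
\[
\eta=\delta^n/2,\qquad\ell=1-\log\mu(U).
\]
Choose a smooth function $0\leq h\leq1$ supported in $U$ with $\int h\,d\mu\geq\mu(U)/2$, and let
\[
f=(1-\eta)\frac{h}{\int h\,d\mu}+\eta.
\]
This is a smooth positive probability density, with $f\leq2/\mu(U)\leq e^\ell$ and $\int_{Y\setminus U}f\,d\mu\leq\eta$. By Yau's theorem \cite{Yau} there is a K\"ahler potential $\psi$ with $\MA(\psi)=f\,d\mu$ and $\min\psi=0$.

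Consider its envelope $w=w^\ell$. By Proposition \ref{mass}, the second term of (\ref{rooftop}) has mass at least $2\eta$, of which at most $\eta$ lies outside $U$. So $\MA(w)(U)\geq\eta$. Lemmas \ref{CLN} and \ref{L1} now give
\[
\eta\lambda\leq\int_Y|u|\MA(w)\leq nC_1+n\ell.
\]
By the definition of $\ell$, this says
\[
\mu(\{u<-\lambda\})\leq e^{1+C_1}e^{-\eta\lambda/n}.
\]
Hence for $0<c<\eta/n$,
\[
\int_Ye^{-cu}d\mu=1+\int_0^\infty ce^{c\lambda}\mu(\{u<-\lambda\})\,d\lambda\leq1+\frac{c\,e^{1+C_1}}{\eta/n-c}.
\]
The right side is at most $2$ for sufficiently small $c=c(n,\kappa)$.
\end{proof}

\section{Application to Calabi-Yau manifolds and families}

We will repeatedly use that for a probability measure $d\nu$ and $0\leq\theta\leq1$,
\begin{equation}\label{Jensen}
\int e^{-\theta v}d\nu\leq\Big(\int e^{-v}d\nu\Big)^\theta,\qquad\int(-v)\,d\nu\leq\log\int e^{-v}d\nu.
\end{equation}

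\subsection{Calabi-Yau measure with arbitrary background}

We keep the notation of Theorem \ref{CY}. In this subsection all constants depend only on $n$. The next lemma compares the Laplace and Monge-Amp\`ere equations, an idea familiar from \cite{GPSS}\cite{GT}, and used for eigenvalue bounds in \cite{Cao}.

\begin{lem}\label{diameter}
We have $D^2\leq C\Lambda$.
\end{lem}

\begin{proof}
Both sides scale linearly with $\omega$, so assume $D=1$. Let $\Delta$ be the Laplacian of $\omega_{CY}$, and let $\xi$ be a first eigenfunction, with $\Delta\xi=-\lambda_1\xi$ and $\norm{\xi}_{L^\infty}=1$. Cheng's eigenvalue comparison \cite{Cheng} gives $\lambda_1\leq C$. Since $\xi=e^{\lambda_1}e^\Delta\xi$, (\ref{heat}) shows that $a:=\int\xi^2d\mu\geq C^{-1}$.

Put $\epsilon=2^{-n-1}$ and $\zeta=\int(1+\epsilon\xi)^nd\mu$. As $\int\xi\,d\mu=0$, we have
\[
1\leq\zeta\leq1+2^n\epsilon^2a=1+\epsilon a/2.
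\]
By Yau's theorem we can solve
\[
(\omega_{CY}+dd^c\psi)^n=\zeta^{-1}(1+\epsilon\xi)^n\omega_{CY}^n,\qquad\sup(\phi+\psi)=0.
\]
Both $\phi$ and $\phi+\psi$ lie in $PSH_0(Y,\omega)$, so $\norm{\psi}_{L^1}\leq2\Lambda$. The arithmetic-geometric mean inequality gives $n+\Delta\psi\geq n\zeta^{-1}(1+\epsilon\xi)$. Multiply by $1+\xi\geq0$ and integrate:
\[
n-\lambda_1\int_Y\xi\psi\,d\mu\geq n\,\frac{1+\epsilon a}{1+\epsilon a/2}\geq n+\frac{n\epsilon a}{4}.
\]
Therefore $2\lambda_1\Lambda\geq n\epsilon a/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
The function $-\phi$ is $\omega_{CY}$-psh. Lemma \ref{L1}, applied to $D^{-2}\omega_{CY}$ with $\kappa=0$, gives
\[
\norm{\phi}_{L^\infty}=\sup(-\phi)\leq\int_Y(-\phi)\,d\mu+CD^2\leq\Lambda+CD^2.
\]
With Lemma \ref{diameter}, this proves $R:=\norm{\phi}_{L^\infty}+D^2\leq C\Lambda$.

For $u\in PSH_0(Y,\omega)$, the function $v=u-\phi$ is $\omega_{CY}$-psh with $\sup v\geq0$. Hence $u\geq(v-\sup v)-\norm{\phi}_{L^\infty}$. Theorem \ref{main} for $\omega_{CY}$, with $c=c(n,0)$, gives
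\[
\int_Ye^{-cu/R}d\mu\leq2e^c.
\]
The second inequality in (\ref{Jensen}) now yields $\Lambda\leq CR$. The first, together with $R\leq C\Lambda$, yields the Skoda estimate.
\end{proof}

\subsection{Semialgebraic estimates}

We turn to the setting of Theorem \ref{family}, whose proof is independent of the preceding arguments. Constants may now depend on the family and on the chosen exponents, but not on $b$. Since $\rho\geq2$, multiplicative constants can be absorbed into powers of $\rho$.

By the Tarski-Seidenberg theorem, images of semialgebraic sets and partial suprema of semialgebraic functions are semialgebraic \cite{BCR}. A semialgebraic function of one variable grows at most polynomially \cite[Section 2.6]{BCR}. Applying this to $r\mapsto\sup_{T\cap\{\rho\leq r\}}F$ gives the following \L ojasiewicz type principle:
\begin{equation}\label{Loj}
F\text{ semialgebraic and locally bounded on }T\quad\Longrightarrow\quad F\leq\rho^C.
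\end{equation}

For example, write $d\mu_b=f_b\,\omega_b^n$. The ratio $\max f_b/\min f_b$ can be computed from any local algebraic generator of the direct image of $K_{X/B}$, so it is continuous and semialgebraic in $b$. Since $\min f_b\leq1/\int\omega_b^n$, which is constant, we obtain
\begin{equation}\label{density}
f_b\leq\rho(b)^C.
\end{equation}

Volumes need not depend semialgebraically on parameters. The next lemma provides a substitute, by iterating weak $L^1$-norms. We write $|\cdot|$ for Lebesgue measure.

\begin{lem}\label{proxy}
Let $\Sigma_y\subset[0,1]^k$ be a semialgebraic family of sets. There is a semialgebraic function $W(y)\geq0$ such that for every $0<\theta<1$,
\[
W(y)\leq|\Sigma_y|\leq(1-\theta)^{-k}W(y)^\theta.
\]
\end{lem}

\begin{proof}
Let $W_0(x_1,\ldots,x_k,y)$ be the indicator function of $\Sigma_y$, and define
\[
W_j(x_{j+1},\ldots,x_k,y)=\sup_{\lambda>0}\ \lambda\,\big|\{x_j\in[0,1]:W_{j-1}>\lambda\}\big|.
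\]
The members of a semialgebraic family of subsets of $[0,1]$ are unions of a bounded number of points and intervals, with semialgebraic endpoints. Their lengths are therefore semialgebraic, and so is each $W_j$. Chebyshev's inequality gives $W_j\leq\int_0^1W_{j-1}\,dx_j$, while
\[
\int_0^1W_{j-1}^\theta\,dx_j\leq\int_0^\infty\theta\lambda^{\theta-1}\min(1,W_j/\lambda)\,d\lambda=\frac{W_j^\theta}{1-\theta}.
\]
Since $W_0^\theta=W_0$, Fubini's theorem shows that $W=W_k$ works.
\end{proof}

For all large $m$, the spaces $H^0(X_b,\mathcal O(m))$ form a vector bundle over $B$, and their elements are restrictions of homogeneous polynomials of degree $m$. We measure sections in the Fubini-Study norm.

\begin{prop}\label{sections}(Negative powers of sections)
Fix such an $m$, and $0<\beta<\alpha_T$. There is $C$ such that for all $b\in T$ and all $\sigma\in H^0(X_b,\mathcal O(m))$ with $\sup|\sigma|\geq1$,
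\[
\int_{X_b}|\sigma|^{-2\beta/m}d\mu_b\leq\rho(b)^C.
\]
\end{prop}

\begin{proof}
We may assume $\sup|\sigma|=1$. Choose a rational $\beta'\in(\beta,\alpha_T)$, and $\theta<1$ with $\theta\beta'>\beta$.

We first show that $\int_{X_b}|\sigma|^{-2\beta'/m}\omega_b^n$ is bounded when $b$ ranges over a compact subset of $T$. The pairs $(b,\sigma)$ then form a compact set. At each pair, $m^{-1}\log|\sigma|^2\in PSH_0(X_b,\omega_b)$, so the integral converges for some exponent larger than $\beta'$. The theorem of Demailly-Koll\'ar \cite[Thm 0.2]{DK} says that if $|g|^{-2c'}$ is locally integrable and holomorphic functions $g_j$ converge to $g$ locally uniformly, then $|g_j|^{-2c}\to|g|^{-2c}$ in $L^1_{loc}$ for $0<c<c'$. Applied in local product charts for $X\to B$, it gives the bound.

Next, cover $\mathbb{CP}^N$ by the closed unit polydiscs $Q_i$ of the standard affine charts. Let $\mathrm{pr}_{i,I}:Q_i\to\C^n$ range over the projections to $n$ of the affine coordinates. On $X_b\cap Q_i$, the form $\omega_b^n$ is uniformly comparable to the sum over $I$ of the pullbacks of the Euclidean volume form. Almost every fibre of $\mathrm{pr}_{i,I}$ meets $X_b$ in at most $d$ points. So for semialgebraic $\Sigma\subset X_b$, the area formula gives
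\[
C^{-1}\int_\Sigma\omega_b^n\leq\sum_{i,I}\big|\mathrm{pr}_{i,I}(\Sigma\cap Q_i)\big|\leq C\int_\Sigma\omega_b^n.
\]
Take $\Sigma=\{x\in X_b:|P|^2<\epsilon\}$, where $P$ is a homogeneous polynomial of degree $m$. Applying Lemma \ref{proxy} to each projection and summing, we get a semialgebraic function $W(b,P,\epsilon)$ with
\[
C^{-1}W\leq\int_\Sigma\omega_b^n\leq CW^\theta.
\]
The function
\[
F(b)=\sup\Big\{\epsilon^{-\beta'/m}\,W(b,P,\epsilon):\ 0<\epsilon\leq1,\ \sup_{X_b}|P|=1\Big\}
\]
is semialgebraic. It is locally bounded on $T$, by the first step and Chebyshev's inequality. From (\ref{Loj}) and (\ref{density}) we conclude that
\[
\mu_b(\{|\sigma|^2<\epsilon\})\leq\rho(b)^C\epsilon^{\theta\beta'/m},\qquad0<\epsilon\leq1.
\]
As $\theta\beta'>\beta$, integrating this distribution bound proves the claim.
\end{proof}

\subsection{Uniform Skoda estimate in families}

We reduce psh functions to sections by the method of Demailly \cite[Appendix A]{CS}, keeping track of the constants. We use the original form of the Ohsawa-Takegoshi theorem, writing $|g|^2$ for the measure defined by a holomorphic form $g$ of top degree.

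\begin{thm}\label{OT}\cite{OT}
Let $U$ be a Stein manifold, $\Psi$ a psh function, and $z$ a holomorphic function with $dz\neq0$ along $U'=\{z=0\}$. For every holomorphic top form $g$ on $U'$ with $\int_{U'}e^{-\Psi}|g|^2<\infty$, there is a holomorphic top form $\tilde g$ on $U$, equal to $g\wedge dz$ along $U'$, such that
\[
\int_U\frac{e^{-\Psi}|\tilde g|^2}{(1+|z|^2)^2}\leq C\int_{U'}e^{-\Psi}|g|^2.
\]
The constant depends at most on the dimension.
\end{thm}

\begin{lem}\label{extension}
For every smooth $u\in PSH_0(X_b,\omega_b)$ and every integer $k\geq1$, there is $\sigma\in H^0(X_b,\mathcal O(k+2n))$ with
\[
\sup|\sigma|\geq1,\qquad\int_{X_b}|\sigma|^2e^{-ku}d\mu_b\leq C(n)\max f_b.
\]
\end{lem}

\begin{proof}
Choose $x$ with $u(x)=0$. After a unitary change of coordinates, $x$ is the origin of the affine chart $\{Z_0\neq0\}=\C^N$, and $T_xX_b$ is spanned by the first $n$ axes. The set $U\subset X_b\cap\C^N$ where $dz_1\wedge\cdots\wedge dz_n\neq0$ is Stein. So are its smooth slices
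\[
U_j=U\cap\{z_{j+1}=\cdots=z_n=0\},\qquad0\leq j\leq n.
\]
The weight $\Psi=k\big(u+\log(1+|z|^2)\big)$ is psh on $U$ and vanishes at $x$.

Start with the indicator function of $x$ on the finite set $U_0$. Extend from $U_{j-1}$ to $U_j$ by Theorem \ref{OT}, using the weight $\Psi+2\sum_{i<j}\log(1+|z_i|^2)$. After $n$ steps we have a holomorphic $n$-form $g$ on $U$ with
\[
g(x)=dz_1\wedge\cdots\wedge dz_n,\qquad\int_Ue^{-ku}(1+|z|^2)^{-k-2n}|g|^2\leq C(n).
\]
Normalise $\Omega$ by $|\Omega|^2=d\mu_b$, and write $g=h\Omega$. Then $|h(x)|^{-2}$ is a dimensional multiple of $f_b(x)$. The section $\sigma=h(x)^{-1}h\,Z_0^{k+2n}$ has $|\sigma(x)|=1$ and satisfies the required integral bound. Being square integrable, it extends across the hypersurface $X_b\setminus U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
By decreasing approximation and monotone convergence we may assume that $u$ is smooth. Fix $k>\alpha$ so large that Proposition \ref{sections} applies to
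\[
m=k+2n,\qquad\beta=\frac{\alpha m}{k-\alpha}<\alpha_T.
\]
Take $\sigma$ from Lemma \ref{extension}. By H\"older's inequality, (\ref{density}) and Proposition \ref{sections},
\[
\int_{X_b}e^{-\alpha u}d\mu_b\leq\Big(\int_{X_b}|\sigma|^2e^{-ku}d\mu_b\Big)^{\alpha/k}\Big(\int_{X_b}|\sigma|^{-2\beta/m}d\mu_b\Big)^{1-\alpha/k}\leq\rho(b)^C.
\]
The case $\gamma<\alpha$ follows from (\ref{Jensen}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{curve}]
Up to a fixed constant factor, $\omega_X|_{X_t}$ is the metric $\omega_b$ of a family as above, with $B=S\setminus\{0\}$. Take $t$ to be an algebraic local coordinate, and let $T=\{0<|t|\leq r\}$ with $r$ so small that $\alpha_T>\alpha$. On $T$ we have $\log\rho\leq C|\log|t||$. Now apply Theorem \ref{family} to $|\log|t||\,u$, with $\gamma=\beta/|\log|t||$.

If $\alpha>\alpha_*$, then by the definition of the alpha invariant the supremum is infinite for $\beta=\alpha|\log|t||$ along a sequence $t\to0$.

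Finally, suppose the essential skeleton has positive dimension. By \cite{LT}, the Ricci-flat metrics in the classes $[\omega_t]$ have diameter bounded below. Theorem \ref{CY} then gives $\Lambda\geq C^{-1}$ for $(X_t,\omega_t)$, and the lower bound follows from (\ref{Jensen}).
\end{proof}

\subsection{Uniform $L^\infty$-estimates}

We quote Ko\l odziej's estimate \cite{Kolodziej} in its uniform form.

\begin{thm}\label{Kol}\cite[Thm 3.1]{Li}
Let $\psi$ be a K\"ahler potential on $(Y,\omega)$ with $\sup\psi=0$. If the probability measure $\omega_\psi^n/\int_Y\omega^n$ satisfies (\ref{Skoda}), then $\norm{\psi}_{L^\infty}\leq C(n,\alpha,A)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{Linfty}]
For part 1, let $Q=\norm{f}_{L^q}\geq1$ and $q'=q/(q-1)$. Theorem \ref{main} and H\"older's inequality give
\[
\int_Ye^{-cu/(q'D^2)}f\,d\mu\leq2Q,\qquad\forall u\in PSH_0(Y,\omega).
\]
By (\ref{Jensen}) for the probability measure $f\,d\mu$, we get
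\[
\int_Ye^{-\gamma u}f\,d\mu\leq2,\qquad\gamma=\frac{c\log2}{q'D^2\log(2Q)}.
\]
Thus $(Y,\gamma\omega,f\,d\mu)$ satisfies (\ref{Skoda}) with $\alpha=1$ and $A=2$. Theorem \ref{Kol}, applied to $\gamma\psi$, gives $\norm{\psi}_{L^\infty}\leq C(n)/\gamma$.

For part 2, Theorem \ref{family} with $T=B$ and (\ref{Jensen}) show that $\Lambda\leq C\log\rho(b)$ for $(X_b,\omega_b)$. Now apply Theorem \ref{CY}.
\end{proof}

\end{document}
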